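\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[A spectral set with no periodic spectrum]
{A Planar Spectral Set with no Periodic Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite union of polygons $\Omega\subset\R^2$ such that
$L^2(\Omega)$ has an orthogonal basis of exponentials, but no such basis
has a periodic set of frequencies. Two is the least dimension in which a
bounded set can behave in this way. In each dimension $d\geq3$ we obtain
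a spectral set none of whose spectra is invariant under even one
non-zero translation.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^d$ be a bounded set of positive Lebesgue measure
$m(\Omega)$. Write $e(s):=\exp(2\pi is)$, and write $tx$ for the inner
product of $t,x\in\R^d$. A set $\T\subset\R^d$ is a \emph{spectrum} for
$\Omega$ if the functions
\[
   e_t(x):=e(tx),\qquad t\in\T,
\]
are an orthogonal basis of $L^2(\Omega)$, and $\Omega$ is
\emph{spectral} if it has a spectrum. A vector $s$ is a \emph{period} of
$\T$ if $\T+s=\T$. We call $\T$ \emph{periodic} if its periods span
$\R^d$. Our result is

\begin{theorem}\label{T:main}
For each $d\geq2$ there is a spectral set $\Omega\subset\R^d$, a finite
union of convex polytopes, with the following property.
\begin{enumerate}
\item[(a)] If $d=2$, all periods of all spectra for $\Omega$ lie on one
line. In particular, $\Omega$ has no periodic spectrum.
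\item[(b)] If $d\geq3$, no spectrum for $\Omega$ has a non-zero period.
\end{enumerate}
\end{theorem}

\begin{remark}
Iosevich and Kolountzakis \cite{IK} proved that every spectrum of a
bounded subset of $\R$ is periodic. So the assertion that every bounded
spectral set in $\R^d$ has a periodic spectrum is true exactly when
$d=1$. The spectrum we exhibit is the union of two periodic sets with
incommensurable period lattices. We make no claim that $\Omega$ is
connected, or that it tiles.
\end{remark}

Fuglede \cite{Fu} conjectured that the spectral sets are the sets that
tile by translations. For the unit cube $\Q:=[0,1)^d$ more is true: its
spectra are precisely its tiling sets. This was shown for periodic sets
by Jorgensen and Pedersen \cite{JP}, and in general by Iosevich and
Pedersen \cite{IP} and by Lagarias, Reeds and Wang \cite{LRW}. Thus the
square already has many non-periodic spectra, obtained by sliding the
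rows of $\Z^2$. Theorem \ref{T:main} says that such sliding can be
forced.

Fuglede's conjecture holds for convex bodies \cite{LM}. It is false in
general \cite{Tao}, \cite{KM}, even in the plane \cite{Zh}. Spectral
convex bodies have lattice spectra, and the spectral sets in these
counterexamples come from finite groups and have periodic spectra. On
the line, periodicity \cite{BM}, \cite{IK} and rationality \cite{FS} of
spectra reduce the conjecture to finite cyclic groups. By Theorem
\ref{T:main} the first step of that reduction is unavailable in the
plane.

For tilings the corresponding assertion is the periodic tiling
conjecture. It holds for bounded tiles of $\R$ \cite{LW}, in $\Z^2$
\cite{Bh}, and for rational polygonal sets \cite{DGGM1}; an axis-parallel
polygonal tile always tiles by a finite union of translated lattices
\cite{DGGM2}. The conjecture was disproved in high dimensions by
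Greenfeld and Tao \cite{GT}, and in dimension three in \cite{OA}. Both
counterexamples encode a $p$-adic Sudoku puzzle on $\Z^2$, and store its
entries in further dimensions. Our obstruction is instead the
incommensurability of two lattices, and needs no further dimension.

Several of our tools have predecessors. The encoding of constraints by a
system of tiles is developed in \cite{GT}. Our tests in Lemmas
\ref{L:cycle} and \ref{L:tests} are spectral counterparts of the
dependence, cycle and activation tests of \cite{OA}; blocks of two prime
sizes and the groups $\Z/q^2\Z$ are used there for a similar purpose.
The limit argument in Lemma \ref{L:simplex} follows Greenfeld and Lev
\cite{GL} and Lev and Liu \cite{LL}. The bricks in Section
\ref{S:finite} are in the spirit of the polyboxes of \cite{KP}. From
\cite{IP} we take the sliding of part of a spectrum, and the proof of
completeness by equality in Bessel's inequality.

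Section \ref{S:properties} contains three general lemmas, and Section
\ref{S:finite} solves a problem in a finite group. We construct $\Omega$
and a spectrum in Section \ref{S:exists}, and examine all its spectra in
Section \ref{S:none}. We write $\Z_n:=\Z/n\Z$ and
$\widehat\mu(\xi):=\int e(\xi x)\,d\mu(x)$. The dual of a lattice $M$ is
$M^*:=\{\xi:\xi M\subset\Z\}$. Densities of discrete sets are computed
along cubes centered at the origin.

\section{Plan}
We start from a set of the form $\Q'+F\be_d$, where $\Q'$ is a
rearranged unit cube and $F\subset\Z$ is finite. Two frequencies are
orthogonal whenever the difference of their last coordinates is a zero of
$\sum_{n\in F}e(ns)$. Parts of a spectrum that are orthogonal for this
reason can slide past each other.

By moving finitely many tiny simplices we impose equations on the
differences of a spectrum. These equations confine each part to a coset
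of one of two incommensurable lattices, and make it obey a finite system
of rules attached to that lattice. The rules are so designed that the
parts of one kind can never be numerous enough to form a basis, whereas
parts of the two kinds together can. So both lattices occur, and a
multiple of any period lies in their intersection.

\section{Spectral Properties}\label{S:properties}
The first lemma will show at one stroke that our construction gives a
set and that the set is spectral.

\begin{lemma}\label{L:bessel}
Let $f$ be a bounded measurable function of compact support with values
in $\{0,1,2,\ldots\}$, and let $\Omega:=\{f\geq1\}$. Let $\T$ be a finite
disjoint union of translated lattices, of density $\rho=\int f>0$. If
$\widehat f(t-t')=0$ for all distinct $t,t'\in\T$, then $f=\one_\Omega$
almost everywhere and $\T$ is a spectrum for $\Omega$.
\end{lemma}
\begin{proof}
Bessel's inequality in $L^2(\Omega,f\,dm)$, applied to $e_\xi/f$, gives
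\[
   S(\xi):=\sum_{t\in\T}|\widehat{\one}_\Omega(\xi-t)|^2
   \leq\rho\int_\Omega\frac{dm}{f}\leq\rho\,m(\Omega).
\]
The function $S$ is a finite sum of bounded periodic functions, and its
mean is $\rho\,m(\Omega)$ by Plancherel's Theorem. Hence $f=1$ almost
everywhere on $\Omega$. The convolution of $\rho\,m(\Omega)-S$ with a
non-negative continuous function of compact support is non-negative,
Bohr almost periodic and of mean zero, so it vanishes. Therefore Bessel's
inequality is an equality for almost every $\xi$. The corresponding
$e_\xi$ lie in the closed span of the $e_t$, and they span a dense
subspace of $L^2(\Omega)$.
\end{proof}

The next lemma turns small simplices into equations. We use the standard
fact \cite{La} that a spectrum for a finite union of polytopes $\Omega$
has uniform density $m(\Omega)$: it has $(m(\Omega)+o(1))R^d$ points in a
cube of side $R$, uniformly in the position of the cube.

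\begin{lemma}\label{L:simplex}
Suppose that, almost everywhere,
\[
   \one_\Omega=f_0+\sum_{j=0}^J\mu_j*(\one_{\Delta_j}+\one_{\Delta'_j}),
\]
where $f_0$ is a finite sum of indicator functions of simplices, the
$\mu_j$ are finitely supported measures of total mass zero, and the
$\Delta_j,\Delta_j'$ are simplices such that
\begin{enumerate}
\item[(i)] no edge of $\Delta_j$ or $\Delta_j'$ is parallel to any other
edge of any of the simplices, those in $f_0$ included;
\item[(ii)] for each $j$, the edge vectors of $\Delta_j$ and $\Delta'_j$
together generate a dense subgroup of $\R^d$.
\end{enumerate}
If $\T$ is a spectrum for $\Omega$, then there is a set $\T'$ of density
$m(\Omega)$, having every period of $\T$ as a period, such that all the
$\widehat\mu_j$ vanish on $\T'-\T'$.
\end{lemma}
\begin{proof}
For a simplex $\Delta$ with vertices $v_0,\ldots,v_d$ put
\[
   \Psi_\Delta(\theta,\xi):=\frac{d!\,m(\Delta)}{(2\pi i)^d}
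   \sum_{k=0}^d\frac{e(v_k\xi)}{\prod_{l\neq k}(v_k-v_l)\theta}.
\]
By the classical formula, $\widehat{\one}_\Delta(\xi)=\Psi_\Delta(\xi,\xi)$
when no denominator vanishes. Let $\Psi$ be the sum of the $\Psi_\Delta$
for the simplices in $f_0$ and of the functions
$\widehat\mu_j(\xi)(\Psi_{\Delta_j}+\Psi_{\Delta'_j})$. It is defined for
$\theta$ outside finitely many hyperplanes, it is homogeneous of degree
$-d$ in $\theta$, and $\widehat{\one}_\Omega(\xi)=\Psi(\xi,\xi)$. In $\xi$
it is a trigonometric polynomial with frequencies in a fixed finite set
$E$.

Since $\widehat{\one}_\Omega\neq0$ near the origin, $\T$ is uniformly
discrete. So every sequence of translates of $\T$ has a locally
convergent subsequence. The limit is again an orthogonal set of
frequencies, has the same uniform density, and keeps every period.

Fix $\theta$ outside the hyperplanes. Choose real numbers $r_n$ such that
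$s_n:=r_{n+1}-r_n\to\infty$, the sets $\T-r_n\theta$ converge to a set
$\T_1$, and $e(r_nv\theta)$ converges for every $v\in E$. For
$\xi\in\T_1-\T_1$ there are $\xi_n\in\T-\T$ with
$\xi_n=\xi+s_n\theta+o(1)$. As $e(s_nv\theta)\to1$ for $v\in E$, we have
for large $n$
\[
   0=s_n^d\,\widehat{\one}_\Omega(\xi_n)=\Psi(\xi_n/s_n,\xi_n)
   \longrightarrow\Psi(\theta,\xi).
\]
So $\Psi(\theta,\cdot)$ vanishes on $\T_1-\T_1$, and this property passes
to limits of translates of $\T_1$. The functions $\Psi(\theta,\cdot)$
span a finite dimensional space. After finitely many repetitions we
therefore reach a set $\T'$ with $\Psi(\theta,\xi)=0$ for all $\theta$
and all $\xi\in\T'-\T'$.

Fix such a $\xi\neq0$ and an edge $[v_0,v_1]$ of $\Delta_j$ or
$\Delta_j'$. Multiply $\Psi(\theta,\xi)$ by $(v_0-v_1)\theta$, and let
$\theta$ tend to a generic point of the hyperplane $(v_0-v_1)\theta=0$.
By (i) only two terms survive, and they give
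$\widehat\mu_j(\xi)(e(v_0\xi)-e(v_1\xi))=0$. By (ii) the edge can be
chosen so that the second factor is not zero.
\end{proof}

The last lemma concerns finite abelian groups $X$ and $Y$. A \emph{test}
is a list $G$ of $|X|$ characters of $X\times Y$, and
$\widehat G:=\sum_{\chi\in G}\chi$. A map $R:X\to Y$ \emph{passes} $G$ if
the members of $G$ are orthogonal on the graph of $R$. A square matrix
with unimodular entries has orthogonal rows exactly when it has
orthogonal columns. So $R$ passes $G$ if and only if $\widehat G$
vanishes at all differences of distinct points of the graph. We write
$G_0$ for the test consisting of the characters of $X$. Every map passes
$G_0$, and $\widehat G_0(x,y)=0$ if and only if $x\neq0$.

\begin{lemma}\label{L:cycle}
Let $X=\prod_{r\in\Pi}\Z_r$, where $\Pi$ is a finite set of primes. Let
$r_1,\ldots,r_n\in\Pi$ be distinct and let $\chi_1,\ldots,\chi_n$ be
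characters of $X\times Y$. There is a test $G$ with the following
property. Suppose that $\psi_j(x):=\chi_j(x,R(x))$ is independent of
$x_{r_l}$ whenever $l\neq j$. Then $R$ passes $G$ if and only if, for each
choice of the coordinates other than $x_{r_1},\ldots,x_{r_n}$, some
$\psi_j$ is constant in $x_{r_j}$.
\end{lemma}
\begin{proof}
Read $j$ modulo $n$, and let $G$ consist of the characters
\[
   \chi^{k}(x,y):=e\Big(\sum_{r\in\Pi}\frac{k_rx_r}{r}\Big)
   \prod_{j\,:\,k_{r_{j+1}}\neq0}\chi_j(x,y),\qquad k\in X.
\]
Write $x'$ for the other coordinates. For fixed $x'$, the sum of
$\chi^k\overline{\chi^{k'}}$ over the corresponding part of the graph is,
up to a unimodular factor, a product of $n$ sums, one over each
$x_{r_j}$.

Assume the condition, let $k\neq k'$, and put
$I:=\{j:k_{r_j}\neq k'_{r_j}\}$. If $I$ is empty, the $\chi_j$ cancel and
we are summing a non-trivial character of $X$. If $j\in I$ and
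$j+1\notin I$, then $\chi_j$ cancels and the sum over $x_{r_j}$ is zero.
In the remaining case $I$ contains every $j$, and for each $x'$ the sum
belonging to a constant $\psi_j$ is zero.

Conversely, let $R$ pass $G$. Use the orthogonality of $\chi^k$ to
$\chi^0$ and Fourier inversion in $x'$. This gives
$\prod_j\sum_{x_{r_j}}e(k_{r_j}x_{r_j}/r_j)\psi_j=0$ for each $x'$ and all
non-zero $k_{r_1},\ldots,k_{r_n}$. So for each $x'$ some $\psi_j$ has no
non-zero frequency.
\end{proof}

For $n=1$ the hypothesis is empty. Thus there is a test for the statement
that a given character of $R(x)$ does not depend on $x_r$. We call it an
\emph{independence test}.

\section{A finite system that needs a hole}\label{S:finite}
Let $F$ be a set of characters of $Y$ and $\G$ a family of tests. We say
that $y,y'\in Y$ are \emph{separated} if $\sum_{\chi\in F}\chi(y-y')=0$.
A set $A\subset X\times Y$ is \emph{compatible} if, for any distinct
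$(x,y),(x',y')\in A$, either $y$ and $y'$ are separated or
$\widehat G(x-x',y-y')=0$ for all $G\in\G$.

\begin{theorem}\label{T:finite}
There are cyclic groups $X,Y$, with orders prime to any given positive
integer, a set $F$ of characters of $Y$ containing the trivial character,
and a finite family of tests $\G$ containing $G_0$, such that:
\begin{enumerate}
\item[(a)] Every compatible set has fewer than $|X||F|$ elements.
\item[(b)] There are a set $C\subset Y$ of $|F|$ pairwise separated points
and distinct $c_0,c_1\in C$ with this property. For each non-empty
$H\subset\{c_0,c_1\}$ there is a compatible set $A_H$ of
$|X|(|F|-|H|)$ elements whose second coordinates are separated from every
point of $H$.
\item[(c)] Any list of $n$ points of $Y$ has at least $n/|F|$ terms no two
of which are separated.
\end{enumerate}
\end{theorem}

We first describe the groups. Choose distinct primes, none dividing the
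given integer, as follows: $p_i,p_i'$ and then $q_i>p_ip_i'$ for
$i=0,1,2$; two primes $f_1,f_2$; and $3(q_1+q_2)+2$ further primes. The
further primes and the $p_i,p_i'$ are the \emph{bit primes}. With $\Pi$
the set of all the chosen primes, let
\[
   X:=\prod_{r\in\Pi}\Z_r,\qquad
   Y:=\prod_{p\text{ a bit prime}}\Z_p\times\Z_{f_1}\times\Z_{f_2}
   \times\prod_{i=0}^2\Z_{q_i^2}.
\]
Both are cyclic. For $x\in X$ we write $\omega:=x_{q_0}$,
$\sigma:=(x_{q_1},x_{q_2})$ and $\tau:=(x_{f_1},x_{f_2})$. The
coordinates of $y\in Y$ are called $y_p$, $\alpha_1,\alpha_2$ and
$w_0,w_1,w_2$, and $z_i:=w_i\bmod q_i$ for $i=1,2$. Let $F$ be the
discrete rectangle of characters
\[
   y\mapsto e\Big(\sum_{i=1}^2j_i\Big(\frac{\alpha_i}{f_i}
   +\frac{z_i}{q_i}\Big)\Big),\qquad0\leq j_i<q_i.
\]
Summing geometric series, we find that $y$ and $y'$ are separated if and
only if $\alpha_i=\alpha_i'$ and $z_i\neq z_i'$ for some $i$. This is a
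discrete form of the Keller condition in \cite{IP}.

Let $\V$ be the set of pairs $v=(v_1,v_2)$ of arbitrary functions
$v_i:\Z_{f_i}\to\Z_{q_i}$. The \emph{brick} of $y$ is
\[
   B(y):=\{v\in\V:v_1(\alpha_1)=z_1,\ v_2(\alpha_2)=z_2\}.
\]
Two points are separated exactly when their bricks are disjoint, and each
brick has $|\V|/|F|$ elements. Averaging over $v\in\V$ proves part (c).

Since $q_i>p_ip_i'$, we can partition $\Z_{q_i}$ into blocks of sizes
$p_i$ and $p_i'$. Let $\theta_i$ be the indicator function of the union
of the blocks of size $p_i$. A \emph{word} assigns $0$ or $1$ to each bit
prime. The bits at $p_i,p_i'$ are called $\varepsilon_i,\varepsilon_i'$.
Two of the other bits are called $m_1,m_2$. The rest form three groups of
$q_i$ bits for each $i=1,2$. Each such group is indexed by $\Z_{q_i}$,
and \emph{spells} $s$ if its only $1$ is at the place $s$. A word is
\emph{admissible} if the groups spell elements
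$a_i,b_i,\ell_i\in\Z_{q_i}$, and
\begin{gather*}
   \varepsilon_i+\varepsilon_i'=1\quad(i=0,1,2),\\
   \varepsilon_i=\theta_i(a_i),\quad\ell_i=a_i-b_i\quad(i=1,2),
   \qquad(\ell_1,\ell_2)\neq(0,0),\\
   m_1=1\ \text{ if }\varepsilon_0=1\text{ and }\ell_2\neq0,\\
   m_2=1\ \text{ if }\varepsilon_0=0\text{ and }
   (\ell_2=0\text{ or }\ell_1=2).
\end{gather*}
One should think of $(\ell_1,\ell_2)$ as a position relative to a hole,
and of $m_i=1$ as an order to slide in direction $i$.

Given $R:X\to Y$, we regard the coordinates of $R(x)$ as functions of
$x$. The first of our conditions on $R$ is:
\begin{enumerate}
\item[(R1)] $\alpha_1,\alpha_2,z_1,z_2$ depend only on $(\omega,\tau)$,
and $y_p$ is independent of $x_r$ for every bit prime $r\neq p$.
\end{enumerate}
If (R1) holds, $R$ determines a word at each $(\omega,\sigma,\tau)$: the
bit at $p$ is $1$ if $y_p-x_p$ is constant in $x_p$, and is $0$
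otherwise. The other conditions are:
\begin{enumerate}
\item[(R2)] All these words are admissible.
\item[(R3)] If $p$ belongs to $a_i$, then $y_p$ depends only on $x_p$ and
$\sigma_i$. If $p$ belongs to $\ell_i$, then $y_p$ is independent of
$\sigma$. If $p$ belongs to $m_i$, then $y_p$ is independent of $\tau$.
\item[(R4)] If $p$ belongs to $b_i$, then $y_p$ is a function of $x_p$
and $\sigma_i-z_i$ alone.
\item[(R5)] Wherever $m_i=1$, the function $\alpha_i-\tau_i$ is constant
in $\tau_i$.
\item[(R6)] Each of $\varepsilon_0,\varepsilon_1,\varepsilon_2$ takes both
values.
\end{enumerate}
We call $R$ \emph{regular} if two further conditions hold. First, each
$y_p$ is affine in $x_p$, with slope $0$ or $1$, when the other
coordinates are fixed. Second, for $(p,p',q)=(p_i,p_i',q_i)$, $i=0,1,2$,
and fixed values of the other coordinates, the map
\[
   (x_p,x_{p'},x_q)\mapsto(x_p-y_p,\ x_{p'}-y_{p'},\ w_i)
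\]
is a bijection onto the product of $\Z_p\times\Z_{p'}$ and a coset of
$q\Z_{q^2}$.

\begin{lemma}\label{L:tests}
There is a finite family of tests $\G$, containing $G_0$, such that every
map passing all of $\G$ satisfies \textup{(R1)--(R6)}, and every regular
map satisfying \textup{(R1)--(R5)} passes all of $\G$.
\end{lemma}
\begin{proof}
Conditions (R1) and (R3) are expressed by independence tests. Let $\Phi$
be the automorphism of $X\times Y$ that replaces $\sigma_i$ by
$\sigma_i-z_i$ for $i=1,2$. By (R1) it takes the graph of $R$ to the
graph of another map, and (R4) is a set of independence statements about
that map. So (R4) is expressed by independence tests composed with
$\Phi$.

For each inadmissible word $(\beta_p)$, apply Lemma \ref{L:cycle} to all
the bit primes and the characters $e((y_p-(1-\beta_p)x_p)/p)$. The test
says that at each $(\omega,\sigma,\tau)$ some $y_p$ is affine with slope
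$1-\beta_p$. This implies that the word $(\beta_p)$ does not occur, and
for regular maps the converse holds too. These tests give (R2).

For (R5), let $p$ be the prime of $m_i$. Apply Lemma \ref{L:cycle} to the
primes $p,f_i$ and the characters $e(y_p/p)$,
$e((\alpha_i-\tau_i)/f_i)$; its hypothesis holds by (R1) and (R3). The
test says that everywhere $y_p$ is constant in $x_p$ or
$\alpha_i-\tau_i$ is constant in $\tau_i$. This implies (R5), and is
equivalent to it for regular maps.

Finally, for $(p,p',q)=(p_i,p_i',q_i)$ take the test with characters
\[
   e\Big(\frac{k_p(x_p-y_p)}{p}+\frac{k_{p'}(x_{p'}-y_{p'})}{p'}
   +\frac{k_qw_i}{q^2}+\sum_{r\neq p,p',q}\frac{k_rx_r}{r}\Big),
   \qquad0\leq k_r<r.
\]
A regular map passes it. Indeed, if two indices differ at $p$, $p'$ or
$q$, the sum over $(x_p,x_{p'},x_q)$ vanishes; otherwise the sum over the
other coordinates vanishes. Any map passing this test has
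$\sum_xe((x_p-y_p)/p)=0$. If $\varepsilon_i$ were always $1$, this sum
would be $p$ times a sum of $|X|/p$ roots of unity of order dividing $p$.
Such a sum is not zero, because $p$ does not divide $|X|/p$. In the same
way $\varepsilon_i'$ is not always $1$. Since
$\varepsilon_i+\varepsilon_i'=1$, we get (R6).
\end{proof}

We use this family $\G$. For $A\subset X\times Y$ and $v\in\V$ put
\[
   A_v:=\{(x,y)\in A:v\in B(y)\}.
\]
Then $A$ is compatible if and only if, for every $v$, all the
$\widehat G$ vanish at the differences of distinct points of $A_v$.

\begin{proof}[Proof of Theorem \ref{T:finite}(a)]
Suppose $A$ is compatible and $|A|\geq|X||F|$. By the test $G_0$, the
points of $A_v$ have distinct first coordinates. The average of $|A_v|$
is at least $|X|$. Hence every $A_v$ is the graph of a map $R_v$, which
passes $\G$ and so satisfies (R1)--(R6).

For each $x$ the bricks $B(y)$ with $(x,y)\in A$ partition $\V$. By (R1)
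the partition depends only on $(\omega,\tau)$; we call it the
\emph{layer} $(\omega,\tau)$. A \emph{piece} is a layer together with one
of its bricks. If $B$ is a piece and $x$ belongs to its layer, then
$R_v(x)$ is the same for all $v\in B$. Thus $B$ has coordinates
$\alpha_i(B)$, $z_i(B)$, and carries an admissible word for each
$\sigma$. By (R3) its labels $\ell_i(B)$ do not depend on $\sigma$.

Join two pieces if they intersect, and call the connected components
\emph{clusters}. All pieces containing a given $v$ lie in one cluster,
which is said to \emph{cover} $v$. Apply (R3) and (R4) at common points
of pieces. This shows that each cluster has functions
$a_i,b_i:\Z_{q_i}\to\Z_{q_i}$ such that the word of each of its pieces $B$
at $\sigma$ spells $a_i(\sigma_i)$ and $b_i(\sigma_i-z_i(B))$. Therefore
\begin{equation}\label{E:label}
   \ell_i(B)=a_i(s)-b_i(s-z_i(B))\qquad\text{for all }s\in\Z_{q_i}.
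\end{equation}
The function $a_i$ is not constant, by (R6) and
$\varepsilon_i=\theta_i(a_i)$.

An \emph{$i$-line} is a subset of $\V$ on which $v_i$ is arbitrary and
$v_{3-i}$ is fixed. We make two observations.

(1) \emph{If two pieces $B,B'$ containing $v$ have different $\alpha_i$,
then their cluster covers the $i$-line through $v$.} The pieces of one
layer cut this line into disjoint sets of the form $\{v_i(\alpha)=z\}$.
Two such sets with different $\alpha$ intersect. So all pieces in the
layer of $B$ that meet the line have the same $\alpha_i$, and they all
meet $B'$. This proves (1). By (R5), the observation applies whenever
$m_i=1$ in some word of $R_v$.

(2) \emph{If a cluster covers an $i$-line, then on this cluster
$\ell_i(B)$ is a bijective function of $z_i(B)$.} At the point of the
line where $v_i$ is the constant function $z$, every piece has $z_i=z$.
Taking $z=0$ and $z=1$ in (\ref{E:label}) shows that $b_i(s)-b_i(s-1)$ is
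a constant $k$. So $b_i$ and $a_i$ are affine with slope $k$, whence
$k\neq0$ and $\ell_i(B)=kz_i(B)+\text{const}$. This proves (2). It also
shows that the line has a point at which all pieces have any prescribed
value of $\ell_i$.

Every cluster covers a line. Otherwise, by (1), all pieces containing a
point $v$ covered by it have the same $\alpha_1,\alpha_2$. They then have
the same $z_i=v_i(\alpha_i)$, and the same labels. But $\varepsilon_0$
takes both values in the words of $R_v$. So one of these words has
$m_1=1$ if $\ell_2\neq0$, and one has $m_2=1$ if $\ell_2=0$. By (1) the
cluster covers a line after all.

If a cluster covers a $1$-line, choose $v$ on it at which all pieces have
$\ell_1=2$. A word of $R_v$ with $\varepsilon_0=0$ has $m_2=1$, so the
cluster covers a $2$-line. If it covers a $2$-line, choose $v$ on it at
which all pieces have $\ell_2=1$. A word with $\varepsilon_0=1$ has
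$m_1=1$, so the cluster covers a $1$-line. Hence each cluster covers
lines of both kinds. Every $1$-line meets every $2$-line, so there is
only one cluster. By (2) we can now choose constant functions $v_1,v_2$
so that the pieces containing $v$ have $(\ell_1,\ell_2)=(0,0)$. This
contradicts admissibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finite}(b)]
Let $C$ consist of the points with $0\leq w_i<q_i$ for $i=1,2$ and all
other coordinates zero. Let $c_0$ and $c_1$ be its points with
$(w_1,w_2)=(0,0)$ and $(1,0)$. The set $A_{\{c_1\}}$ can be taken to be a
translate of $A_{\{c_0\}}$. So let $H=\{c_j:j\in I\}$, where $I=\{0\}$ or
$I=\{0,1\}$.

For $(p,p',q)=(p_i,p_i',q_i)$, number the elements of each block of
$\Z_q$ consecutively, and let $\kappa(s)$ be the number of $s$. Put
\begin{equation}\label{E:seed}
   y_p:=\theta_i(x_q)\,(x_p+\kappa(x_q)),\qquad
   y_{p'}:=(1-\theta_i(x_q))\,(x_{p'}+\kappa(x_q)).
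\end{equation}
Let $x_p,x_{p'}$ vary freely. As $x_q$ runs through a block of size $p$,
the pair $(x_p-y_p,x_{p'}-y_{p'})=(-\kappa(x_q),x_{p'})$ takes each value
$p$ times. On a block of size $p'$ it similarly takes each value $p'$
times. In all it takes each value $q$ times. So there is a function
$n_i(x_p,x_{p'},x_q)\in\Z_q$ that makes $(x_p-y_p,x_{p'}-y_{p'},n_i)$ a
bijection of $\Z_p\times\Z_{p'}\times\Z_q$.

For $x\in X$ and $z\in(\Z_{q_1}\times\Z_{q_2})\setminus(I\times\{0\})$
consider the word $(\beta_p)$ with
\begin{gather*}
   \varepsilon_i=1-\varepsilon_i'=\theta_i(x_{q_i}),\qquad
   a_i=\sigma_i,\qquad b_i=\sigma_i-z_i,\qquad\ell_i=z_i,\\
   m_1=1\iff\varepsilon_0=1,\ z_2\neq0;\qquad
   m_2=1\iff\varepsilon_0=0,\ z_1\notin I.
\end{gather*}
It is admissible. Define $y(x,z)\in Y$ by (\ref{E:seed}), by
$y_p:=\beta_px_p$ for the other bit primes, and by
\[
   w_0:=q_0n_0,\qquad w_i:=z_i+q_in_i,\qquad\alpha_i:=m_i\tau_i
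   \qquad(i=1,2),
\]
where $z_i$ is read as an integer in $[0,q_i)$. Let $A=A_H$ be the set of
all $(x,y(x,z))$. It has $|X|(|F|-|H|)$ elements.

For fixed $x$ the bricks $B(y(x,z))$ partition
\[
   \V_H:=\{v:(v_1(0),v_2(0))\notin I\times\{0\}\}.
\]
This is clear when all $\alpha_i$ are zero. Changing $\alpha_1$ along a
complete row of the $z$-grid preserves the union of its bricks, and so
does changing $\alpha_2$ along a complete column; for each $x$ we do only
one of these two things. The bricks of the points of $H$ miss $\V_H$,
which gives the required separation.

Thus $A_v$ is empty for $v\notin\V_H$. For $v\in\V_H$ it is the graph of
the map $R_v(x)=y(x,z)$ in which $z_i=v_i(m_i\tau_i)$ and
\[
   m_1=1\iff\theta_0(\omega)=1,\ v_2(0)\neq0;\qquad
   m_2=1\iff\theta_0(\omega)=0,\ v_1(0)\notin I.
\]
Here $m_i$ depends only on $\omega$, and $\alpha_i,z_i$ only on
$(\omega,\tau)$. Conditions (R1)--(R5) can now be read off from the
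definition of $y(x,z)$, and $R_v$ is regular by the choice of the $n_i$.
By Lemma \ref{L:tests} each $R_v$ passes $\G$. So $A$ is compatible.
\end{proof}

\section{Two lattices make a spectrum}\label{S:exists}
Take two systems $(X_\nu,Y_\nu,F_\nu,\G_\nu)$, $\nu=1,2$, from Theorem
\ref{T:finite}, with $N_1:=|Y_1|$ and $N_2:=|Y_2|$ coprime. Put
$N:=N_1N_2$, and make the identifications
\[
   X_\nu=\Z_{P_\nu},\qquad Y_\nu=N_\nu^{-1}\Z/\Z,\qquad
   Y_1\oplus Y_2=N^{-1}\Z/\Z.
\]
Add to $\G_\nu$ the test $G_1$ obtained by multiplying the members of
$G_0$ by $e(y)$. Since $\widehat G_1=e(y)\widehat G_0$, the compatible
sets do not change. From now on $F$ is the set of
$n\in\{0,\ldots,N-1\}$ such that $y\mapsto e(ny)$ restricts to a member
of $F_\nu$ on each $Y_\nu$. It contains $0$, and $|F|=|F_1||F_2|$. Put
$\phi(s):=\sum_{n\in F}e(ns)$. For $y,y'\in Y_1\oplus Y_2$, we have
$\phi(y-y')=0$ if and only if their components are separated in $Y_1$ or
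in $Y_2$.

Let $\be_1,\ldots,\be_d$ be the standard basis of $\R^d$, put
$\be_0:=\be_d$, and let $\gamma:=2^{1/3}$. For $1\leq j\leq d-1$ put
\[
   u_{1,j}:=\be_j,\qquad u_{2,j}:=\be_j+\gamma\be_{j-1},
\]
with one exception: if $d\geq3$, then $u_{1,1}:=\be_1+\gamma\be_{d-1}$.
Let $K_\nu$ be the lattice spanned by the $u_{\nu,j}$ and $\be_d$. Let
$M_\nu$ be the lattice spanned by the $u_{\nu,j}$ and $N_\nu\be_d$. The
basis of $K_\nu$ is unitriangular after the coordinates are reordered, so
$K_\nu$ is a tiling set for $\Q$. Also $\be_d\in M_1+M_2$. We claim that
\begin{equation}\label{E:meet}
   M_1^*\cap M_2^*=
   \begin{cases}\Z\be_1,&d=2,\\ \{0\},&d\geq3.\end{cases}
\end{equation}
Let $\xi$ be in the intersection; then $\xi_2,\ldots,\xi_d\in\Z$. If
$d=2$, both $\xi_1$ and $\xi_1+\gamma\xi_2$ are integers, and the claim
follows. If $d\geq3$, then $\xi_1\in\Z+\gamma\Z$ and $\gamma\xi_1\in\Z$.
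Since $1,\gamma,\gamma^2$ are rationally independent, $\xi_1=0$. The
remaining conditions say that $\gamma\xi_j\in\Z$ for all $j\geq2$, so
$\xi=0$.

Define a surjective homomorphism
\[
   \pi_\nu:M_\nu^*\to X_\nu\times Y_\nu,\qquad
   \pi_\nu(\xi):=(u_{\nu,1}\xi\bmod P_\nu,\ \xi_d\bmod1).
\]
Its kernel is a sublattice of $K_\nu^*$ of density $1/P_\nu$. Let $D_\nu$
be the set of $\xi\in M_\nu^*$ such that either $\pi_\nu(\xi)=0$ or
$\widehat G(\pi_\nu(\xi))=0$ for all $G\in\G_\nu$.

\begin{lemma}\label{L:spectrum}
There is a finite disjoint union $\T$ of translates of $\ker\pi_1$ and
$\ker\pi_2$, of density $|F|$, such that each $\xi\in\T-\T$ has
$N\xi_d\in\Z$ and satisfies $\phi(\xi_d)=0$ or $\xi\in D_1\cup D_2$.
\end{lemma}
\begin{proof}
Write $C,c_j,A_H$ for the objects of Theorem \ref{T:finite}(b) in the
first system and $C',c_j',A'_H$ for those in the second. For $c'\in C'$
let $H(c'):=\{c_j:c'\neq c_j'\}$, a non-empty subset of $\{c_0,c_1\}$.
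Represent the points of $C$ and $C'$ by real numbers, and let $\T$ be the
union of the sets
\[
   \pi_1^{-1}(A_{H(c')})+c'\be_d\quad(c'\in C'),\qquad
   \pi_2^{-1}(A'_{\{c_j'\}})+c_j\be_d\quad(j=0,1).
\]
Differences within one of these sets are as required, by compatibility.
Differences between two of them have $\phi(\xi_d)=0$. Indeed, two sets of
the first kind are separated in $Y_2$, and the two sets of the second
kind are separated in $Y_1$. The sets indexed by $c'$ and by $j$ are
separated in $Y_1$ if $c'\neq c_j'$, and in $Y_2$ if $c'=c_j'$. In
particular the sets are disjoint, and the density of $\T$ is
\[
   \sum_{c'\in C'}\big(|F_1|-|H(c')|\big)+2(|F_2|-1)=|F_1||F_2|.
   \qedhere
\]
\end{proof}

Next we rearrange the cube. Let $\Q_\nu$ be the half-open parallelepiped
spanned by the basis of $K_\nu$. For $x\in\Q$ there is an integer $n_\nu$
with $x+n_\nu\be_d\in\Q_\nu+M_\nu$. Choose $n(x)\in\{0,\ldots,N-1\}$
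congruent to $n_\nu$ modulo $N_\nu$ for both $\nu$, and let
$\Q':=\{x+n(x)\be_d:x\in\Q\}$. Up to a null set $\Q'$ is a finite union
of polytopes. It is a fundamental domain for each $K_\nu$, and it
coincides with $\Q_\nu$ modulo $M_\nu$. Hence
$\widehat{\one}_{\Q'}=\widehat{\one}_{\Q_\nu}$ on $M_\nu^*$. The right side
vanishes if one of the numbers $u_{\nu,j}\xi$, $\xi_d$ is a non-zero
integer. A point $\xi\in D_\nu$ either lies in $K_\nu^*$ or, by the test
$G_0$, has $u_{\nu,1}\xi\neq0$. Therefore
\begin{equation}\label{E:cube}
   \widehat{\one}_{\Q'}=0\quad\text{on }(D_1\cup D_2)\setminus\{0\}.
\end{equation}

A \emph{move} is a finite sum $h=\sum_k(\delta_{\zeta_k'}-\delta_{\zeta_k})$
of differences of point masses, such that the \emph{starting points}
$\zeta_k$ are distinct interior points of $\Q'$ and $\widehat h=0$ on
$D_1\cup D_2$. We need moves of two kinds.

\begin{lemma}\label{L:lattices}
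There are finitely many moves whose Fourier transforms have
$M_1^*\cup M_2^*$ as their common zero set.
\end{lemma}
\begin{proof}
Let $V:=\R\be_2$ if $d=2$, and $V:=\R^d$ if $d\geq3$. Let $W$ be the
group of pairs $(g_1,g_2)\in M_1\times M_2$ with $g_1-g_2\in V$. It
projects onto each $M_\nu$, and the differences $g_1-g_2$ are dense in
$V$. For $d=2$ this is clear from the bases, and for $d\geq3$ it follows
from (\ref{E:meet}).

Let the open ball of radius $2\eta$ about $\zeta$ lie in $\Q'$. Any two
points of a dense subset of $V$ are joined within it by a chain with
steps shorter than $\eta$. So $W$ is generated by its elements with
$|g_1-g_2|<\eta$, and hence by finitely many of them. For each of these
generators, and each sum of two of them, take
\[
   h:=\delta_{\zeta+g_1}-\delta_\zeta
   +\delta_{\zeta-g_2}-\delta_{\zeta+g_1-g_2};
\]
if $g_1=g_2$, keep only the first two terms. Then $\widehat h(\xi)=0$ if
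and only if $e(g_1\xi)=1$ or $e(g_2\xi)=1$. So $h$ is a move, and
$\widehat h$ vanishes on $M_1^*\cup M_2^*$.

If $\xi\notin M_1^*\cup M_2^*$, then $e(g_1\xi)\neq1$ for some generator
and $e(g_2\xi)\neq1$ for some generator. Both inequalities hold for one
of these two generators or for their sum.
\end{proof}

By (\ref{E:meet}) the lattices $M_1$ and $M_2$ are incommensurable. For
$\nu=1,2$ we may therefore fix $g^{(\nu)}\in M_{3-\nu}$ with no non-zero
multiple in $K_\nu$.

\begin{lemma}\label{L:moves}
For each $G\in\G_\nu$ there are a move $h$, a point $o\in\R^d$ and
integers $n_j$ such that, for $\xi\in M_\nu^*$ with $\pi_\nu(\xi)=(x,y)$,
\begin{equation}\label{E:move}
   \widehat h(\xi)=e(o\xi)\sum_{j=0}^{P_\nu-1}e(g^{(\nu)}\xi)^j\,e(n_jy)
   \Big[e\Big(\frac{jx}{P_\nu}\Big)\widehat G(x,y)-\widehat G_0(x,y)\Big].
\end{equation}
\end{lemma}
\begin{proof}
Write $P,u,g$ for $P_\nu,u_{\nu,1},g^{(\nu)}$. For $0\leq j<P$ and
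$k\in\Z_P$, let $\zeta_{j,k}$ be the point of $\Q'$ congruent to
$o+jg+ku/P$ modulo $K_\nu$. These points are distinct by the choice of
$g$. For almost every $o$ they are interior points; fix such an $o$.
Since $\Q'$ coincides with $\Q_\nu$ modulo $M_\nu$, there are integers
$n_j$, independent of $k$, with
\[
   \zeta_{j,k}\equiv o_j+ku/P\pmod{M_\nu},\qquad o_j:=o+jg+n_j\be_d.
\]

Let the members of $G$ be $e(k_sx/P+l_sy)$, $0\leq s<P$, with integers
$k_s,l_s$. The target point $o_j+(k_s+j)u/P+l_s\be_d$ differs from
$\zeta_{s,k_s+j}$ by an element of $\Z g+\Z\be_d+M_\nu\subset M_1+M_2$.
So we can move $\zeta_{s,k_s+j}$, by a vector of $M_{3-\nu}$, to a point
congruent to this target modulo $M_\nu$. As $(j,s)$ varies, each starting
point is used once. The resulting measure $h$ has $\widehat h=0$ on
$M_{3-\nu}^*$, and satisfies (\ref{E:move}) on $M_\nu^*$. Every bracket
in (\ref{E:move}) vanishes for $\xi\in D_\nu$, so $h$ is a move.
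\end{proof}

\begin{proof}[Construction of $\Omega$ and proof that it is spectral]
Let $h_1,\ldots,h_J$ be all the moves given by Lemmas \ref{L:lattices}
and \ref{L:moves}. Let $\zeta$ be an interior point of $\Q'$, which we
regard as the starting point for the index $j=0$. Put
\[
   \delta_F:=\sum_{n\in F}\delta_{n\be_d},\qquad
   \mu_0:=\delta_{\zeta+N\be_d}-\delta_\zeta,\qquad
   \mu_j:=\delta_F*h_j\quad(j\geq1).
\]
Choose tiny simplices $\Delta_j,\Delta_j'$, placed near generic points
close to the origin, so that their translates by the respective starting
points are pairwise disjoint subsets of $\Q'$. Then
\[
   f:=\delta_F*\one_{\Q'}
   +\sum_{j=0}^J\mu_j*(\one_{\Delta_j}+\one_{\Delta_j'})
\]
takes non-negative integer values, and $\int f=|F|$. Triangulate $\Q'$
and let $f_0:=\delta_F*\one_{\Q'}$. Conditions (i) and (ii) of Lemma
\ref{L:simplex} hold for almost every choice of the vertices, the second
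by Kronecker's Theorem. We make such a choice.

Let $\T$ be as in Lemma \ref{L:spectrum}, and let $0\neq\xi\in\T-\T$.
Then $\widehat\mu_0(\xi)=0$, so
\[
   \widehat f(\xi)=\phi(\xi_d)\Big(\widehat{\one}_{\Q'}(\xi)
   +\sum_{j=1}^J\widehat h_j(\xi)
   \big(\widehat{\one}_{\Delta_j}(\xi)+\widehat{\one}_{\Delta_j'}(\xi)\big)
   \Big).
\]
Either the first factor is zero, or $\xi\in D_1\cup D_2$. In that case
the second factor is zero, by (\ref{E:cube}) and the definition of a
move. By Lemma \ref{L:bessel}, $f$ is almost everywhere the indicator
function of a set $\Omega$ with spectrum $\T$. Since $f$ is constant on
the cells of a finite arrangement of hyperplanes, we may take $\Omega$ to
be a finite union of convex polytopes.
\end{proof}

\section{No spectrum is periodic}\label{S:none}
It remains to show that neither lattice can be dispensed with.

\begin{proof}[Proof of Theorem \ref{T:main}]
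Let $\T$ now be any spectrum for $\Omega$. Let $\T'$ be given by Lemma
\ref{L:simplex}, and translate it so that $0\in\T'$. It has density
$|F|$. Since $\widehat\mu_0$ vanishes on $\T'$, it is the union of the
classes
\[
   \T_y:=\{t\in\T':t_d\equiv y\bmod1\},\qquad y\in Y_1\oplus Y_2.
\]
Let $Y^+$ be the set of $y$ for which $\T_y$ has positive upper density.
Call $y,y'\in Y^+$ \emph{adjacent} if $\phi(y-y')\neq0$; this includes
the case $y=y'$.

Let $y,y'$ be adjacent. Since
$\widehat\mu_j(\xi)=\phi(\xi_d)\widehat h_j(\xi)$ for $j\geq1$, every
$\widehat h_j$ vanishes at all differences of points of
$\T_y\cup\T_{y'}$. By Lemma \ref{L:lattices} these differences lie in
$M_1^*\cup M_2^*$. It follows that $\T_y\cup\T_{y'}$ lies in a single
coset of $M_1^*$ or of $M_2^*$. For if
$t-t_0\in M_1^*\setminus M_2^*$ and $t'-t_0\in M_2^*\setminus M_1^*$,
then $t-t'$ is in neither lattice. Say that $y\in Y^+$ has \emph{type}
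$\nu$ if $\T_y$ lies in a coset of $M_\nu^*$. The type is unique, because
$M_1^*\cap M_2^*$ has density zero. Hence the type $\nu$ is constant on
each connected component of $Y^+$, and the classes of that component lie
in one coset of $M_\nu^*$.

We claim that both types occur. Suppose that all of $Y^+$ has type $1$;
the other case is the same. For each component choose a base point $t_0$
in one of its classes, and give each point $t$ in its classes the label
\[
   \big(u_{1,1}(t-t_0)\bmod P_1,\ t_d\bmod1\big)
   \in X_1\times(Y_1\oplus Y_2).
\]
Points with the same label lie in a coset of $\ker\pi_1$, which has
density $1/P_1$. Let $A$ be the set of labels carried by a set of
positive upper density. Since $\T'$ has density $|F|$, we have
$|A|\geq P_1|F|$.

Take two distinct labels in $A$ with adjacent second coordinates, and let
$(x,y)$ be their difference. Fix a point $t'$ with the second label, and
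let $t$ run over the points with the first. Then $\xi:=t-t'$ lies in
$M_1^*$, so $y\in Y_1$ and $\pi_1(\xi)=(x,y)$. The subgroup
$\{\xi\in M_1^*:e(g^{(1)}\xi)=1\}$ has infinite index in $M_1^*$, by the
choice of $g^{(1)}$, and so it has density zero. Thus $e(g^{(1)}\xi)$
takes infinitely many values as $t$ varies. For each $G\in\G_1$ the sum
in (\ref{E:move}) is a polynomial in $e(g^{(1)}\xi)$, with coefficients
independent of $t$, that vanishes at all these values. Its constant term
gives $\widehat G(x,y)=\widehat G_0(x,y)$. If $x\neq0$, the right side is
zero. The case $x=0$ cannot occur, because then $y\neq0$ and
$\widehat G_1(0,y)=P_1e(y)\neq\widehat G_0(0,y)$. We conclude that
\begin{equation}\label{E:adjacent}
   x\neq0,\qquad y\in Y_1,\qquad
   \widehat G(x,y)=0\quad\text{for all }G\in\G_1.
\end{equation}

By Theorem \ref{T:finite}(c) for the second system, $A$ has a subset of
at least $|A|/|F_2|\geq P_1|F_1|$ labels, no two of which are separated
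in $Y_2$. Any two of them are separated in $Y_1$, or else their
difference satisfies (\ref{E:adjacent}). So this subset projects
injectively onto a compatible subset of $X_1\times Y_1$. This contradicts
Theorem \ref{T:finite}(a), and the claim is proved.

Finally, let $s$ be a period of $\T$. It is a period of $\T'$, so
$s\in\T'$ and $Ns_d\in\Z$. Thus $Ns$ is a period of every class $\T_y$.
As both types occur, $Ns\in M_1^*\cap M_2^*$. By (\ref{E:meet}), $s$ is
a real multiple of $\be_1$ if $d=2$, and $s=0$ if $d\geq3$.
\end{proof}

\end{document}
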